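\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ch}{\boldsymbol{C}}
\newcommand{\Ext}{\mathcal{E}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Thermalization of the Delta Bose Gas]
{Generalized Eigenstate Thermalization and Relaxation in the Repulsive Delta Bose Gas on the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the strong form of the generalized eigenstate thermalization hypothesis for the Lieb-Liniger gas, at every repulsive coupling and density. Along any sequence of Bethe eigenstates with bounded particle and energy density and with convergent rapidity distribution, the reduced density matrix of every bounded interval converges in trace norm. The limit depends only on the limiting distribution. We also show that, for all but countably many circumferences, the energy levels are rationally independent up to boosts and reflections. It follows that the long-time average of a spatially ergodic initial state is a generalized Gibbs state, provided that pairs of mirror-image eigenstates are not populated together. For the ideal Bose condensate we prove relaxation at most times, to the state predicted by De Nardis, Wouters, Brockmann and Caux.
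\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}
Let $n$ bosons move on a circle of circumference $L$ and repel each other on contact, so that the Hamiltonian is
\begin{equation}\label{ham}
H=-\Delta+g\sum_{1\leq j\neq k\leq n}\delta(x_j-x_k),\qquad g>0 .
\end{equation}
Lieb and Liniger \cite{LL} constructed eigenfunctions $\psi_\lambda$ of $H$ that depend on $n$ rapidities $\lambda_1,\ldots,\lambda_n$. The Bethe equations for the rapidities were solved by Yang and Yang \cite{YY}, and Dorlas \cite{Do} proved that the resulting functions form an orthogonal basis. Van Diejen \cite{vD} gave a second proof of the orthogonality by diagonalizing an integrable lattice version of $H$. The norms are given by Gaudin's determinant \cite{Ko,vD2}. Surveys of the model can be found in \cite{KBI,Ri}.

To use this basis for a macroscopic gas one has to know what an eigenstate looks like in a bounded region when $n$ and $L$ are large. The expected answer is that it depends only on the rapidity distribution
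\begin{equation}\label{nu}
\nu_\lambda=\frac1L\sum_{j=1}^n\delta_{\lambda_j},
\end{equation}
although exponentially many orthogonal eigenstates may share nearly the same distribution. This is the generalized eigenstate thermalization hypothesis \cite{CCR,CE}. Its strong form allows no exceptional eigenstates. The strong form is the one needed away from equilibrium, since an initial state may be supported on an exponentially small fraction of the eigenstates with a given distribution (cf. \cite{BKL,DWBC}). The hypothesis underlies the conjecture of Rigol, Dunjko, Yurovsky and Olshanii \cite{RDYO} that an integrable system relaxes to a generalized Gibbs ensemble, and it is an assumption of the quench action method \cite{CE}.

Both statements have been established for classes of noninteracting systems \cite{IM,CrE}. Relaxation has also been computed for impenetrable bosons \cite{KCC} and for a quantum cellular automaton \cite{KBP}, and Doyon \cite{Dy} has characterized long-time limits of lattice systems under clustering and existence assumptions. For the gas \eqref{ham} at finite $g$, Pozsgay \cite{P1} derived a series for local expectation values whose individual terms depend only on the limit of $\nu_\lambda$, but its convergence was not controlled. Closed formulas are known for the $K$-body densities at a single point \cite{P2,BPC}. In the XXZ chain the density matrix of a segment is a finite multiple sum over Bethe roots \cite{KMT}. An interval of the Bose gas, however, can hold any number of particles, and to our knowledge the hypothesis has remained open for it.

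The purpose of this paper is to prove it. Write $\omega^\lambda_\ell$ for the reduced density matrix of $\psi_\lambda$ on $[0,\ell]$. We show (Theorem \ref{eth:thm}) that, for $L\to\infty$ at bounded particle and energy density,
\begin{equation}
\nu_\lambda\to\rho\quad\Longrightarrow\quad
\|\omega^\lambda_\ell-\omega^\rho_\ell\|_1\to0\quad\text{for all }\ell>0,
\end{equation}
where the state $\omega^\rho$ depends only on $\rho$ and $g$. The rapidities need not be bounded, $\rho$ need not be smooth, and no parameter is assumed small. All ensembles of eigenstates that concentrate at $\rho$ then have the same limit $\omega^\rho$, which we call the generalized Gibbs state.

We apply this to the time evolution. Outside a countable set of circumferences, the energy levels satisfy no rational relations other than those involving boosts or reflections of one and the same state (Theorem \ref{res:thm}). Every spatially ergodic initial state of finite energy density determines a distribution $\rho$. Its long-time average converges to $\omega^\rho$, under a condition that disposes of the twofold reflection degeneracy (Theorem \ref{rel:thm}). For the ideal Bose condensate we verify all hypotheses, show that the state is close to $\omega^\rho$ at most times, and compute $\rho$ (Theorem \ref{bec:thm}). This confirms the prediction of \cite{DWBC}. In these dynamical results the time average is taken before the thermodynamic limit. We obtain no bound on the relaxation time.

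The proof of the main theorem studies the wave function outside the alcove on which it describes the gas. We continue $\psi_\lambda$ analytically in $K$ of its variables and integrate out the others. The resulting kernels $M_K$ determine the local state but cannot be evaluated. Slavnov's determinant \cite{Sl} does evaluate closely related kernels $S_K$, and the two families are connected by a triangular linear system. The main estimate is a bound $|M_K|\leq C^KK!$ that holds for every eigenstate. It is just strong enough to make the solution of the system unique.

The material is organized in the following way. Section \ref{sec2} describes the continuation of wave functions beyond the alcove, and Section \ref{sec3} proves the uniform bound. The limit of $S_K$ is found in Section \ref{sec4}, and eigenstate thermalization is deduced in Section \ref{sec5}. Section \ref{sec6} concerns the energy levels and Section \ref{sec7} the time evolution.

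\section{Wave Functions beyond the Alcove}\label{sec2}
In this section we fix notation and collect the properties of an extension operator. The operator goes back to the work of Gaudin \cite{Ga}, Gutkin \cite{Gu}, and Heckman and Opdam \cite{HO} on the gas on the line.

\subsection{Preliminaries}
Inner products are antilinear in the first argument, and $\hat F(k)=\int F(x)e^{-ik\cdot x}dx$. We write $\Sigma x$ for the sum of the coordinates of $x$. Let
\[
\Ch_n=\{x\in\R^n\mid x_1<\cdots<x_n\},\quad
\Ch_n[a,b]=\Ch_n\cap[a,b]^n,\quad \Ch_n^\pm=\Ch_n\cap\R_\pm^n .
\]
The Hilbert space of the gas is $\mathcal H_{n,L}=L^2(\Ch_n[0,L])$. Put
\begin{equation}
f(a,b)=1+\frac{ig}{a-b},\quad c(k)=\prod_{i<j}f(k_i,k_j),\quad
\Psi(k;x)=\sum_{\sigma\in\mathcal S_n}c(k_\sigma)e^{ik_\sigma\cdot x},
\end{equation}
where $k_\sigma=(k_{\sigma1},\ldots,k_{\sigma n})$. For tuples $a,b$ the symbol $f(a,b)$ means $\prod_{i,j}f(a_i,b_j)$.

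For each set $I=\{I_1<\cdots<I_n\}\subset\mathbb Z+\frac{n+1}2$ the system
\begin{equation}\label{bethe}
L\lambda_j+2\sum_{l=1}^n\arctan\frac{\lambda_j-\lambda_l}{g}=2\pi I_j,\qquad j=1,\ldots,n,
\end{equation}
has a unique real solution, and its components are distinct \cite{YY}. We call it a \emph{Bethe vector}. The normalized functions $\psi_\lambda=\Psi(\lambda;\cdot)/\|\Psi(\lambda;\cdot)\|$ form an orthonormal eigenbasis of $H$ in $\mathcal H_{n,L}$, with energies $E_\lambda=\sum_j\lambda_j^2$ and momenta $\Sigma\lambda=2\pi\Sigma I/L$ \cite{Do}. We regard $\psi_\lambda$ as an analytic function on all of $\R^n$. The Bethe equations then say that
\begin{equation}\label{per}
\psi_\lambda(x_2,\ldots,x_n,x_1+L)=\psi_\lambda(x_1,\ldots,x_n).
\end{equation}
A Bethe vector is \emph{$A$-bounded} if $L\geq1$ and $n+E_\lambda\leq AL$. Constants $C$ depend only on $g$, on $A$, and on parameters shown as subscripts.

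For $\ell<L$ we have
\[
\mathcal H_{n,L}=\bigoplus_K\mathcal H_{K,\ell}\otimes L^2(\Ch_{n-K}[\ell,L]).
\]
A \emph{local observable} is a bounded operator $O=\bigoplus_KO_K$ on $\bigoplus_K\mathcal H_{K,\ell}$, for some $\ell$. (Operators that change the particle number have expectation zero.) Its translate by $a$ is written $\tau_aO$. The reduced density matrix $\omega_\ell$ of a state $\omega$ is defined by $\omega(O)=\Tr\omega_\ell O$. A state on the line is a compatible family of such density matrices. States \emph{converge locally} if their reduced density matrices converge in the trace norm $\|\cdot\|_1$ for every $\ell$.

\subsection{The Extension Operator}
Let $s_j$ exchange $x_j$ and $x_{j+1}$.

\begin{definition}[$g$-Symmetry]
Let $\Omega\subset\R^n$ be open, convex and permutation invariant. A function $G\in L^2_{\rm loc}(\Omega)$ is \emph{$g$-symmetric} if the distribution $(\partial_{j+1}-\partial_j-g)G$ is odd under $s_j$ for every $j<n$.
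\end{definition}

The functions $\Psi(k;\cdot)$ are $g$-symmetric on $\R^n$. Integration along the segment from $x$ to $s_jx$ turns the condition into
\begin{equation}\label{refl}
G(x)-G(s_jx)=-g\int_0^{x_j-x_{j+1}}G\bigl(x-a(e_j-e_{j+1})\bigr)\,da .
\end{equation}
If all variables outside a block of consecutive ones are frozen, then a $g$-symmetric function remains $g$-symmetric in that block, for almost all frozen values.

\begin{lemma}[Locality]\label{loc:lem}
A $g$-symmetric function on $\Omega$ that vanishes on $\Omega\cap\Ch_n$ vanishes on $\Omega$.
\end{lemma}

\begin{proof}
By exhaustion we may assume that $G\in L^2(\Omega)$. Let $\|G\|_t$ be the $L^2(\Omega)$ norm of $e^{-t|x|^2}G$. In the variable $r=x_j-x_{j+1}$ the integral in \eqref{refl} is $\frac12\int_{-r}^rG\,dr'$. After conjugation by the weight its kernel is at most $e^{-t(|r|-|r'|)^2/2}$. Hence $\|G-G\circ s_j\|_t\leq Ct^{-1/2}\|G\|_t$, and so $\|G-G\circ\sigma\|_t\leq C_nt^{-1/2}\|G\|_t$ for all permutations $\sigma$. On each chamber one of the functions $G\circ\sigma$ vanishes. Therefore $\|G\|_t\leq C_nt^{-1/2}\|G\|_t$, and for large $t$ this forces $G=0$.
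\end{proof}

The operators $U_\sigma$ on $L^2(\R^n)$ given by
\[
\widehat{U_\sigma G}(k)=\frac{c(k)}{c(k_\sigma)}\,\hat G(k_\sigma)
\]
form a group of unitaries, and their common fixed vectors are the $g$-symmetric functions. Thus $\Pi=\sum_\sigma U_\sigma$ is $n!$ times the orthogonal projection onto these functions. For $F\in L^2(\Ch_n)$, extended by zero, we put $\Ext F=\Pi F$.

\begin{proposition}[Extension]\label{ext:prp}
\begin{itemize}
\item[(i)] $\Ext F$ is the unique $g$-symmetric function on $\R^n$ equal to $F$ on $\Ch_n$. Moreover
\begin{equation}\label{iso}
\|\Ext F\|^2_{L^2(\R^n)}=n!\,\|F\|^2,\qquad
\|\Ext F\|^2_{L^2(\Ch_{n-m}\times\Ch_m)}=\binom nm\|F\|^2 .
\end{equation}
\item[(ii)] $\Ext$ is real, is bounded on $L^1$ and on $L^\infty$, and commutes with multiplication by functions of $\Sigma x$. If $F$ is supported in $\{x_1\geq0\}$, then all partial sums $x_1+\cdots+x_k$ are nonnegative on the support of $\Ext F$. If $F$ is supported in $\{x_n\leq L\}$, then so is $\Ext F$.
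\item[(iii)] For integrable $F$ one has $\overline{\widehat{\Ext F}(k)}=c(k)^{-1}\int_{\Ch_n}\overline{F(x)}\,\Psi(k;x)\,dx$.
\end{itemize}
\end{proposition}

\begin{proof}
The function with Fourier transform $\hat F(k_\sigma)$ is supported in one chamber. Call a pair $i<j$ inverted if $y_i>y_j$ in that chamber. Then $c(k)/c(k_\sigma)$ is the product over the inverted pairs of
\begin{equation}\label{smat}
\frac{k_i-k_j+ig}{k_i-k_j-ig}=1-2g\int_0^\infty e^{-ga-ia(k_i-k_j)}\,da .
\end{equation}
This factor acts by convolution with a finite real measure on the ray $\R_+(e_i-e_j)$, which proves (ii). Part (iii) holds because $|c(k_\sigma)|=|c(k)|$.

Suppose that $x\in\Ch_n$ and $x=y+v$, where $y$ lies in the closure of the above chamber and $v$ is a nonnegative combination of the inverted $e_i-e_j$. Then $v\cdot x\leq0\leq v\cdot y$, so $v=0$ and $\sigma$ is the identity. Hence $\Ext F=F$ on $\Ch_n$. Uniqueness is Lemma \ref{loc:lem}. Finally $\|\Pi F\|^2=n!\langle F,\Pi F\rangle=n!\|F\|^2$. Applying this identity to each of the two blocks of variables gives the second formula in \eqref{iso}.
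\end{proof}

These statements apply equally to functions with values in a Hilbert space.

\subsection{An Exclusion Principle}
For $h\in L^2(\R)$ define $Z(h):L^2(\Ch_n)\to L^2(\Ch_{n-1})$ by
\[
(Z(h)F)(z)=\int\overline{h(x)}\,\Ext F(x,z)\,dx .
\]
For $z\in\R^{n-1}$ the same integral gives $\Ext Z(h)F$. These are the Zamolodchikov-Faddeev annihilation operators of the model (cf. \cite{CTW,LM}). Equation \eqref{iso} gives $\|Z(h)\|\leq\sqrt n\|h\|_2$, as for free bosons. The repulsion removes the dependence on $n$. Put
\[
\|h\|_*=\sum_{b\in\mathbb Z}\|\hat h\|_{L^2(b,b+1)},\qquad\text{so that}\quad \|h\|_*\leq C\|h\|_{H^{3/4}} .
\]

\begin{proposition}[Exclusion]\label{pauli:prp}
For all $n$ one has $\|Z(h)\|\leq C\|h\|_*$. The same bound holds if the last variable is integrated instead of the first.
\end{proposition}

\begin{proof}
It suffices to treat $h$ with $\|h\|_2=1$ and $\hat h$ supported in an interval of length one. Let $F\in L^2(\Ch_m)$ be a unit vector and $G=\Ext F$. Then $Z(h)^*F$ is the restriction of $\Pi(h\otimes G)/m!$ to $\Ch_{m+1}$. Splitting $\mathcal S_{m+1}$ into its two double cosets with respect to $\mathcal S_m$ gives
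\[
\|Z(h)^*F\|^2=\frac1{m!}\Bigl(\|h\otimes G\|^2+m\langle h\otimes G,U_{s_1}(h\otimes G)\rangle\Bigr).
\]
By \eqref{smat},
\[
U_{s_1}\Phi(x_1,x_2,z)=\Phi(x_2,x_1,z)-2g\int_0^\infty e^{-ga}\Phi(x_2+a,x_1-a,z)\,da .
\]
With $\varphi(a)=\|Z(h(\cdot+a))F\|^2$ we obtain
\begin{equation}\label{zf}
\|Z(h)^*F\|^2=1+\varphi(0)-2g\int_0^\infty e^{-ga}\varphi(a)\,da .
\end{equation}

Let $B<\infty$ be the largest value of $\|Z(h)\|^2$ on the spaces with at most $n$ particles. It is unchanged when $h$ is translated. Suppose that $B>2$, and let $\epsilon>0$ be small. Choose $m<n$ and $F$ such that \eqref{zf} exceeds $B-\epsilon$. Since $0\leq\varphi\leq B$, we get
\[
\varphi(0)\geq B-1-\epsilon\geq B/2,\qquad 2g\int_0^\infty e^{-ga}\varphi(a)\,da\leq1+\epsilon .
\]
The Fourier transform of $\varphi$ is supported in $[-1,1]$, so $|\varphi'|\leq B$ by Bernstein's inequality. Thus $\varphi\geq B/4$ on $[0,\frac14]$, which gives $B\leq2/(1-e^{-g/4})$.

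The last assertion follows because $x\mapsto(-x_n,\ldots,-x_1)$ preserves $g$-symmetry.
\end{proof}

\section{Uniform Estimates}\label{sec3}
Fix a Bethe vector $\lambda$. In this section we estimate the vectors
\begin{equation}
V_K(x)=\psi_\lambda(x,\cdot)\in\mathcal H_{n-K,L},\qquad x\in\R^K,
\end{equation}
with $V_K=0$ for $K>n$. Proposition \ref{pauli:prp} controls only averages over $x$. Pointwise values can be recovered from averages because the frequencies of $V_K$ in each variable belong to $\{\lambda_1,\ldots,\lambda_n\}$.

\subsection{Interpolation}
We use the Tur\'an-Nazarov inequality \cite{Na}. It states that for a combination $F$ of $n$ exponentials with real frequencies, an interval $J$ and a measurable set $X\subset J$, one has $\sup_J|F|\leq(C|J|/|X|)^{n-1}\sup_X|F|$ with an absolute constant $C$. The averaging over translations below is familiar from Nikolskii-type inequalities (cf. \cite{BE}).

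\begin{lemma}\label{filter:lem}
If $\lambda$ is $A$-bounded, then there is a function $\chi$ supported in $[-L/2,L/2]$ such that $\hat\chi(\lambda_j)=1$ for all $j$ and $\|\chi\|_{H^1}\leq C$.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the span of the $e^{i\lambda_jx}$. Put $a=L/16$, and let $\|F\|$ denote the norm in $L^2(-6a,6a)$. For $F\in\mathcal W$ we have $|F|^2\leq\|F\|^2/a$ on at least half of $(-a,a)$. Hence
\[
|F(x)|^2\leq a^{-1}\bigl(C(1+|x|/a)\bigr)^{2n}\|F\|^2,\qquad x\in\R .
\]
Let $\varpi(x)=\exp(-\eta\max(|x|-a,0))$, where $\eta$ is a large absolute multiple of $n/a$. Treating $|x|\leq4a$ and $|x|>4a$ separately, we get
\begin{equation}\label{turan}
\int|F(x+t)|^2\varpi(x)\,dx\leq2\|F\|^2,\qquad |t|\leq2a .
\end{equation}

Consider $\partial=d/dx$ as an operator on $\mathcal W\subset L^2(\varpi\,dx)$. Its eigenvalues are the $i\lambda_j$, and integration by parts gives $\|\partial+\partial^*\|\leq\eta$. Therefore
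\[
\Tr\partial^*\partial=E_\lambda+\tfrac12\Tr(\partial+\partial^*)^2\leq E_\lambda+\tfrac12n\eta^2\leq CL .
\]
For an orthonormal basis $G_\alpha$ of this space there is thus a point $x_0\in(-a,a)$ at which $\sum_\alpha(|G_\alpha|^2+|G_\alpha'|^2)\leq C$. Expand $F(\cdot+x-x_0)$ in this basis and use \eqref{turan}. This gives $|F(x)|^2+|F'(x)|^2\leq C\|F\|^2$ for $|x|\leq a$.

Now let $F_\alpha$ be an orthonormal basis of $\mathcal W\subset L^2(-6a,6a)$, extended by zero. The last bound means that $\sum_\alpha(|F_\alpha|^2+|F_\alpha'|^2)\leq C$ on $[-a,a]$. Fix $w_0\in C_c^\infty(-1,1)$, real and with integral one, put $w(x)=w_0(x/a)/a$, and define
\[
\chi(y)=\sum_\alpha\int w(x)\overline{F_\alpha(x)}F_\alpha(x+y)\,dx,\qquad
\hat\chi=\sum_\alpha\overline{\widehat{wF_\alpha}}\;\hat F_\alpha .
\]
This function is supported in $[-7a,7a]$. Since $\sum_\alpha\overline{F_\alpha(x)}\hat F_\alpha(\lambda_j)=e^{-i\lambda_jx}$ on $[-a,a]$, we have $\hat\chi(\lambda_j)=1$. Bessel's inequality gives $\sum_\alpha|\hat F_\alpha|^2\leq12a$. Hence $\|\chi\|_{H^1}^2\leq12a\sum_\alpha\|wF_\alpha\|_{H^1}^2\leq C$.
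\end{proof}

\subsection{The Main Bound}
We write $\langle\Phi,V\rangle$ for the vector $\int\overline{\Phi(x)}V(x)\,dx$.

\begin{proposition}[Uniform Bound]\label{bound:prp}
For $h_1,\ldots,h_K$ supported in $[-L,L]$,
\begin{equation}\label{multi}
\|\langle h_1\otimes\cdots\otimes h_K,V_K\rangle\|\leq(CK)^{K/2}\prod_{i=1}^K\|h_i\|_* .
\end{equation}
If $\lambda$ is $A$-bounded and $x,x'\in[-L/2,L/2]^K$, then
\begin{equation}\label{point}
\|V_K(x)\|^2\leq C_0^KK!,\qquad \|V_K(x)-V_K(x')\|\leq C_K|x-x'|^{1/4},
\end{equation}
where $C_0$ depends only on $g$ and $A$.
\end{proposition}

\begin{proof}
Let $G=\Ext(1_{\Ch_n[0,L]}\psi_\lambda)$. By Lemma \ref{loc:lem}, $G=\psi_\lambda$ on $(0,L)^n$. For $0\leq a\leq K$ define $W_a:\R^K\to\mathcal H_{n-K,L}$ by
\[
W_a(x)(z)=G(x_{a+1},\ldots,x_K,\,z,\,x_1+L,\ldots,x_a+L).
\]
Applying Proposition \ref{pauli:prp} $K$ times gives, for arbitrary $h_i$,
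\begin{equation}\label{Wa}
\|\langle h_1\otimes\cdots\otimes h_K,W_a\rangle\|\leq C^K\prod_i\|h_i\|_* .
\end{equation}

By Proposition \ref{ext:prp}(ii), $W_a(x)=0$ unless $x_a\leq0\leq x_{a+1}$. So on $\Ch_a\times\Ch_{K-a}$ the function $W_a$ is supported in the closure of $\Ch_K$. By \eqref{per}, the function $F=\sum_aW_a$ on $\Ch_K$ equals $V_K$ on $\Ch_K[-L,L]$. Lemma \ref{loc:lem} then gives $\Ext F=V_K$ on $(-L,L)^K$. For $\Phi$ supported in this cube it follows that
\begin{equation}\label{split}
\langle\Phi,V_K\rangle=\sum_a\int_{\Ch_a\times\Ch_{K-a}}\overline{\Pi\Phi}\;W_a
=\sum_{a=0}^K\frac1{a!\,(K-a)!}\sum_{\sigma\in\mathcal S_K}\langle U_\sigma\Phi,W_a\rangle .
\end{equation}
In the last step we used \eqref{iso} in polarized form. It applies because $\Pi\Phi$ and $W_a$ are both $g$-symmetric in each of the two blocks of variables.

The coefficients in \eqref{split} add up to $2^K$. It is therefore enough to bound $\langle U_\sigma(h_1\otimes\cdots\otimes h_K),W_a\rangle$. This expression involves no support condition, so we may assume that each $\hat h_i$ is supported in an interval $[b,b+1]$. Then $U_\sigma(h_1\otimes\cdots\otimes h_K)$ is the convolution of a permuted tensor product with a function $\mu$, where
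\[
\hat\mu(k)=\frac{c(k)}{c(k_\sigma)}\prod_i\beta(k_i-b_i).
\]
Here the $b_i$ are suitable integers and $\beta\in C_c^\infty(\R)$ is a fixed function equal to one on $[0,1]$.

On the tube $|\operatorname{Im}k_i|\leq g/4K$ each factor \eqref{smat} has modulus at most $e^{2/K}$, so $|c(k)/c(k_\sigma)|\leq e^K$ there. Cauchy's estimate gives $\|\partial_J\hat\mu\|_2\leq C^KK^{|J|}$ for $\partial_J=\prod_{i\in J}\partial_i$, $J\subset\{1,\ldots,K\}$. Consequently
\[
\|\mu\|_{L^1}^2\leq(\pi K)^K\int|\mu(t)|^2\prod_i\Bigl(1+\frac{t_i^2}{K^2}\Bigr)dt\leq(CK)^K .
\]
Since $\|\cdot\|_*$ is translation invariant, this and \eqref{Wa} prove \eqref{multi}.

Lemma \ref{filter:lem} gives
\begin{equation}\label{repro}
V_K(x)=\langle\chi(\cdot-x_1)\otimes\cdots\otimes\chi(\cdot-x_K),V_K\rangle .
\end{equation}
Moreover $\|\chi\|_*\leq C$ and $\|\chi-\chi(\cdot-t)\|_*\leq C|t|^{1/4}$. Now \eqref{point} follows from \eqref{multi}.
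\end{proof}

\section{Scalar Products in the Thermodynamic Limit}\label{sec4}
Keep the notation $G=\Ext(1_{\Ch_n[0,L]}\psi_\lambda)$. In this section we find the limit of the kernels
\begin{equation}\label{SK}
S_K(x,y)=\int_{\Ch_{n-K}}\overline{G(x,z)}\,\psi_\lambda(y,z)\,dz,\qquad x,y\in\R^K,
\end{equation}
with $S_K=0$ for $K>n$. The variables $z$ range here over the whole line.

\subsection{Slavnov's Determinant}
For a Bethe vector $\lambda$ and any $\mu\in\mathbb C^n$, Slavnov's formula \cite{Sl} for the scalar product in $\mathcal H_{n,L}$ reads, in our normalization,
\begin{equation}\label{slav}
\langle\Psi(\lambda),\Psi(\mu)\rangle=
\frac{\prod_{j,k}(\mu_k-\lambda_j+ig)}{\prod_{j<k}(\mu_j-\mu_k)(\lambda_k-\lambda_j)}\,
\det\bigl[T_{\mu_k}(\lambda_j)\bigr]_{j,k=1}^n ,
\end{equation}
where
\[
T_u(k)=t_u(k)-\frac{ie^{iuL}}{(u-k)(u-k-ig)}\prod_{l=1}^n\frac{u-\lambda_l-ig}{u-\lambda_l+ig},
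\quad t_u(k)=\frac{i}{(u-k)(u-k+ig)} .
\]

Let $\kappa(k)=2g/(k^2+g^2)$. For a finite positive measure $\nu$ define an operator on bounded continuous functions by
\[
(\mathcal G_\nu d)(k)=d(k)+\int\kappa(k-k')\bigl(d(k)-d(k')\bigr)\,\nu(dk') .
\]
Dividing by $1+\kappa*\nu$ and summing a Neumann series shows that $\|\mathcal G_\nu^{-1}\|\leq1+2\nu(\R)/g$. On the values at $\lambda_1,\ldots,\lambda_n$, the operator $L\mathcal G_{\nu_\lambda}$ acts by Gaudin's matrix
\[
\mathsf G_{jk}=\delta_{jk}\Bigl(L+\sum_l\kappa(\lambda_j-\lambda_l)\Bigr)-\kappa(\lambda_j-\lambda_k).
\]
The Bethe equations give $T_u(\lambda_j)\to\mathsf G_{jk}/ig$ for $u\to\lambda_k$. At $\mu=\lambda$, formula \eqref{slav} thus becomes the norm formula $\|\Psi(\lambda)\|^2=|c(\lambda)|^2\det\mathsf G$ of \cite{Ko}.

\subsection{The Limit}
The reduction to a determinant of size $K$ in the next proof is the one used in \cite{KMT}.

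\begin{proposition}[Limit of the Scalar Products]\label{slav:prp}
Let $L\to\infty$ along a sequence of $A$-bounded Bethe vectors with $\nu_\lambda\to\rho$ weakly. Then $S_K$ converges, as a distribution on $\R^{2K}$, to a limit $S_K^\rho$ that depends only on $\rho$.
\end{proposition}

\begin{proof}
We have
\[
\Psi(\lambda;y,z)=\sum_kc(k)f(k,\lambda')e^{ik\cdot y}\,\Psi(\lambda';z),
\]
where $k$ runs over the ordered $K$-tuples of distinct components of $\lambda$, and $\lambda'$ consists of the remaining components. Apply Proposition \ref{ext:prp}(iii) first in the variables $z$ and then in all variables. Since $c(u,\lambda')=c(u)f(u,\lambda')c(\lambda')$, this yields
\[
\int e^{iu\cdot x}S_K(x,y)\,dx=\sum_ke^{ik\cdot y}\,
\frac{c(k)f(k,\lambda')}{c(u)f(u,\lambda')}\,
\frac{\langle\Psi(\lambda),\Psi(u,\lambda')\rangle}{\|\Psi(\lambda)\|^2}.
\]
The function $S_K(\cdot,y)$ is integrable and supported in $\{\Sigma x\geq0\}$. So the identity extends from real $u$ to $u\in(\R+2ig)^K$.

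Insert \eqref{slav}, with $\mu$ obtained from $\lambda$ by replacing each $k_a$ by $u_a$. The determinants in the numerator and the denominator differ in $K$ columns. Their ratio is $(ig/L)^K\det[(\mathcal G_{\nu_\lambda}^{-1}T_{u_b})(k_a)]$. The ratio of the prefactors is
\[
\frac{f(u,\lambda')}{f(k,\lambda')}\prod_{a,b}\frac{u_a-k_b+ig}{k_a-k_b+ig}\prod_{a<b}\frac{k_a-k_b}{u_a-u_b}.
\]
All factors containing $\lambda'$ cancel, and we find
\begin{multline}\label{SKhat}
\int e^{iu\cdot x}S_K(x,y)\,dx=\int_{\R^K}
\frac{e^{ik\cdot y}\prod_{a,b}(u_a-k_b+ig)}{\prod_{a<b}(u_a-u_b+ig)(k_b-k_a+ig)}\\
\times\det\bigl[(\mathcal G_{\nu_\lambda}^{-1}T_{u_b})(k_a)\bigr]_{a,b=1}^K\;\nu_\lambda^{\otimes K}(dk).
\end{multline}
Tuples with repeated entries do not contribute, because the determinant vanishes on them.

For $\operatorname{Im}u=2g$ we have $\|t_u\|_\infty\leq C$ and $\|T_u-t_u\|_\infty\leq Ce^{-2gL}$. With $d=\mathcal G_\rho^{-1}t_u$ we also have
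\[
\mathcal G_{\nu_\lambda}^{-1}t_u-d=\mathcal G_{\nu_\lambda}^{-1}(\mathcal G_\rho-\mathcal G_{\nu_\lambda})d .
\]
This tends to zero uniformly, since weak convergence of measures is uniform on bounded equicontinuous families of functions. Now integrate \eqref{SKhat} against a test function in $y$. The integrand becomes a bounded continuous function of $k$ that converges uniformly. Hence the integral converges to the same expression with $\rho$ and $t_{u_b}$ in place of $\nu_\lambda$ and $T_{u_b}$. It is bounded by a polynomial in $|u|$, uniformly in $L$. Fourier inversion in $u$ completes the proof.
\end{proof}

\section{Eigenstate Thermalization}\label{sec5}
In this section the results of Sections \ref{sec2}--\ref{sec4} are combined to determine the local limit of the states $\omega^\lambda=\langle\psi_\lambda,\cdot\;\psi_\lambda\rangle$.

\subsection{Statement}

\begin{theorem}[Generalized Eigenstate Thermalization]\label{eth:thm}
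Let $g>0$. Let $L\to\infty$ along any sequence of Bethe vectors for which $(n+E_\lambda)/L$ is bounded and $\nu_\lambda$ converges weakly to a measure $\rho$. Then there is a translation invariant state $\omega^\rho$ on the line, depending only on $g$ and $\rho$, such that
\[
\|\omega^\lambda_\ell-\omega^\rho_\ell\|_1\longrightarrow0\qquad\text{for every }\ell>0 .
\]
\end{theorem}

\begin{corollary}[Equivalence of Ensembles]\label{ens:cor}
For a sequence $L\to\infty$, let $(p_\lambda)$ be probability distributions on the Bethe vectors such that $\sum p_\lambda(n+E_\lambda)/L$ is bounded and $\nu_\lambda\to\rho$ in probability. Then $\sum p_\lambda\omega^\lambda$ converges locally to $\omega^\rho$.
\end{corollary}

\begin{proof}
Outside a set of probability $O(1/A)$ the Bethe vectors are $A$-bounded. The theorem holds for every sequence. So $\|\omega^\lambda_\ell-\omega^\rho_\ell\|_1$ is uniformly small over all $A$-bounded $\lambda$ with $L$ large and $\nu_\lambda$ close to $\rho$.
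\end{proof}

For the Gibbs ensemble, the behavior of $\nu_\lambda$ is the subject of Yang-Yang thermodynamics \cite{YY,DLP}.

\subsection{Proof}
Define
\begin{equation}
M_K(x,y)=\langle V_K(x),V_K(y)\rangle=\int_{\Ch_{n-K}[0,L]}\overline{\psi_\lambda(x,z)}\,\psi_\lambda(y,z)\,dz .
\end{equation}
Let $\Delta_N(s)=\{w\in\Ch_N^+\mid\Sigma w<s\}$, a set of volume $s^N/N!^2$. For a family $M=(M_K)$ of bounded continuous kernels and $x\in\Ch_K^+$ put
\begin{equation}\label{hier}
(\mathcal AM)_K(x,y)=\sum_{m\geq0}\int_{\Ch_m^-}
\Ext\bigl[1_{\Ch^+_{K+m}}M_{K+m}(\,\cdot\,,(y,z))\bigr](x,z)\,dz .
\end{equation}
The term $m=0$ is $M_K(x,y)$. For $x\in\Delta_K(s)$, Proposition \ref{ext:prp}(ii) allows us to replace $\Ch^+_{K+m}$ by $\Delta_{K+m}(s)$ and $\Ch_m^-$ by $\Ch_m[-s,0]$.

\begin{lemma}\label{hier:lem}
Let $\lambda$ be $A$-bounded, $s\leq L/2$ and $y\in[-L/2,L/2]^K$. Then $S_K(\cdot,y)=(\mathcal AM)_K(\cdot,y)$ on $\Delta_K(s)$. The $m$-th term of \eqref{hier} has norm at most $C_{K,s}^{m+1}/\sqrt{m!}$ in $L^2(\Delta_K(s))$.
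\end{lemma}

\begin{proof}
In \eqref{SK} the last integration variable is at most $L$. Split the integration variables into the negative ones, $z\in\Ch_m[-s,0]$, and the others, $z'\in\Ch_{n-N}[0,L]$, where $N=K+m$. The function $w\mapsto G(w,z')$ is $g$-symmetric on $\R^N$. On $\Ch_N[-L,L]$ it equals $\psi_\lambda(w,z')$ if $w_1>0$, and it vanishes if $w_1<0$. Apply Lemma \ref{loc:lem} on the set $\{w\in(-L,L)^N\mid\Sigma w<s\}$. It gives
\[
G(x,z,\cdot)=\Ext[1_{\Delta_N(s)}V_N](x,z).
\]
Taking the inner product with $V_N(y,z)$ proves the identity. By the Cauchy-Schwarz inequality, \eqref{iso} and \eqref{point}, the norm of the $m$-th term is at most
\[
\binom Nm^{1/2}C_0^NN!\,\Bigl(\frac{s^N}{N!^2}\Bigr)^{1/2}\Bigl(\frac{s^m}{m!}\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{uniq:lem}
Let $M'$ and $M''$ be two families of continuous positive semidefinite kernels on $\R^K\times\R^K$, $K\geq1$, bounded by $C_0^KK!$. If $\mathcal AM'=\mathcal AM''$, then $M_K'=M_K''$ on $\Ch_K^+\times\R^K$ for all $K$.
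\end{lemma}

\begin{proof}
Let $D_N=M'_N-M''_N$. A positive semidefinite kernel is a Gram kernel. So $D_N(w,y)=\langle X(w),Y(y)\rangle$ for continuous functions $X,Y$ with values in a Hilbert space and $\|X\|^2,\|Y\|^2\leq2C_0^NN!$.

Fix $s>0$ and put $B=C_0^2s$ and $\epsilon=1/(8e^2B)$. Suppose that, for some $r\in[0,s)$, every $D_N$ vanishes on $\Delta_N(r)\times\R^N$. This is vacuous for $r=0$. We will show that it remains true with $\min(r+\epsilon,s)$ in place of $r$. The lemma then follows, because $\epsilon$ does not depend on $r$ and $s$ is arbitrary.

Fix $K$, $y\in\R^K$ and $\eta>0$. For $j\geq0$ let $F_j:L^2(\R_-^j)\to L^2(\Ch_{K+j})$ be the operator with kernel
\[
F_j(w,z)=1_{\Delta_{K+j}(s)}(w)\,e^{-\eta\Sigma w}\,D_{K+j}(w,(y,z))\,e^{\eta\Sigma z},
\]
and put $a_j=\sqrt{(K+j)!}\,\|F_j\|_1$. For $j=0$ this is a multiple of an $L^2$ norm. The Gram representation writes $F_j$ as a product of two Hilbert-Schmidt operators, in which $w$ may be restricted to $\Sigma w\geq r$. With $N=K+j$ and $N!\leq2^NK!\,j!$ we get
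\begin{equation}\label{apriori}
a_j\leq\sqrt{N!}\;2C_0^NN!\;e^{-\eta r}\frac{s^{N/2}}{N!}\,(2\eta)^{-j/2}
\leq C_{K,s}\,e^{-\eta r}\sqrt{j!}\,\Bigl(\frac B\eta\Bigr)^{j/2}.
\end{equation}

Since $\Ext$ commutes with functions of the sum of the coordinates, the equation $\mathcal AD=0$ can be written as
\[
F_j(x,z)=-1_{\Delta_{K+j}(s)}(x)\sum_{m\geq1}\int_{\Ch_m^-}(\Ext F_{j+m})\bigl((x,z'),(z,z')\bigr)\,dz' .
\]
The integral is a partial trace over $L^2(\Ch_m^-)$, and a partial trace does not increase the trace norm. By \eqref{iso} the $m$-th term has trace norm at most $\binom{K+j+m}m^{1/2}\|F_{j+m}\|_1$. Thus
\begin{equation}\label{rec}
a_j\leq\sum_{m\geq1}\frac{a_{j+m}}{\sqrt{m!}} .
\end{equation}

Take an integer $J\geq1$ and let $T=\sum_{j\geq J}a_j/\sqrt{(j-J)!}$. For $j<J$, inequality \eqref{rec} gives $a_j\leq a_{j+1}+\cdots+a_{J-1}+T$. Hence $a_0\leq2^{J-1}T$. Now choose $\eta=J/\epsilon$. From \eqref{apriori} and $j!/(j-J)!\leq2^jJ^J$ we obtain
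\[
T\leq2C_{K,s}\,e^{-\eta r}\Bigl(\frac{2BJ}\eta\Bigr)^{J/2}=2C_{K,s}\,e^{-\eta r}(2e)^{-J}.
\]
Therefore
\[
\bigl\|e^{-\eta\Sigma x}D_K(x,y)\bigr\|_{L^2(\Delta_K(s))}\leq a_0\leq C_{K,s}\,e^{-\eta(r+\epsilon)} .
\]
Letting $J\to\infty$ shows that $D_K(x,y)=0$ for $x\in\Delta_K(\min(r+\epsilon,s))$.
\end{proof}

We can now prove Theorem \ref{eth:thm}. By \eqref{point} and the Arzel\`a-Ascoli theorem, every subsequence has a further subsequence along which all $M_K$ converge locally uniformly. The limits $M_K'$ are continuous, positive semidefinite and bounded by $C_0^KK!$. Each term of \eqref{hier} converges because $\Ext$ is bounded on $L^\infty$, and Lemma \ref{hier:lem} dominates the series. So Proposition \ref{slav:prp} gives
\begin{equation}\label{limit}
(\mathcal AM')_K=S_K^\rho\qquad\text{on }\Ch_K^+\times\R^K .
\end{equation}
This is an identity of distributions. Its left side is continuous in $y$ with values in $L^2(\Delta_K(s))$, so it is determined for every $y$. By Lemma \ref{uniq:lem}, $M_K'$ is determined by $\rho$ on $\Ch_K^+\times\R^K$. It is $g$-symmetric in its first argument, so by Lemma \ref{loc:lem} it is determined on $\R_+^K\times\R^K$. Hence the whole sequence $M_K$ converges on that set, to a limit depending only on $\rho$.

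It remains to pass to the reduced density matrix. For $0\leq a<L$ let
\[
M_K^a(x,y)=\int_{\Ch_{n-K}[a,L]}\overline{\psi_\lambda(x,z)}\,\psi_\lambda(y,z)\,dz,\qquad K\geq0 .
\]
By \eqref{point} these kernels are also equicontinuous and bounded by $C_0^KK!$. Singling out the first integration variable gives
\[
M_K^b(x,y)=M_K^a(x,y)-\int_a^bM_{K+1}^t\bigl((x,t),(y,t)\bigr)\,dt ,
\]
and by iteration
\[
M_K^b(x,y)=\sum_{m\geq0}(-1)^m\int_{b>t_1>\cdots>t_m>a}M_{K+m}^a\bigl((x,t),(y,t)\bigr)\,dt .
\]
The $m$-th term is at most $C_0^{K+m}(K+m)!\,(b-a)^m/m!$, which is summable for $b-a\leq1/(2C_0)$. Starting from $a=0$, finitely many such steps show that $M_K^\ell$ converges uniformly on $[0,\ell]^{2K}$, to a limit depending only on $\rho$.

The $K$-particle block of $\omega^\lambda_\ell$ has kernel $M_K^\ell(y,x)$. So each block converges weakly, and its trace converges to the trace of the limit. For positive operators this implies convergence in trace norm. The mean number of particles in $[0,\ell]$ is $n\ell/L\leq A\ell$, so the blocks with $K>K_0$ have total trace at most $A\ell/K_0$. Thus $\omega^\lambda_\ell$ converges in trace norm. Compatibility and translation invariance pass to the limit. \qed

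\section{Absence of Resonances}\label{sec6}
Time averages are governed by the degeneracies among the energies and their differences. In this section these degeneracies are determined for generic $L$.

\subsection{Statement}
Call two sets of quantum numbers \emph{congruent} if one is obtained from the other by a translation or a reflection of $\R$.

\begin{theorem}[Rational Independence]\label{res:thm}
For each $g>0$ there is a countable set $\mathcal X_g\subset(0,\infty)$ with the following property. If $L\notin\mathcal X_g$ and $n\geq2$, then the energies belonging to pairwise noncongruent $n$-element sets $I$ are linearly independent over $\mathbb Q$.
\end{theorem}

The \emph{mirror image} $\lambda^*$ of a Bethe vector has the components $2\Sigma\lambda/n-\lambda_j$. It is a Bethe vector exactly when $\Sigma\lambda\in(\pi n/L)\mathbb Z$. For $L\notin\mathcal X_g$ and fixed momentum, the theorem shows that $E_\mu=E_\lambda$ only for $\mu\in\{\lambda,\lambda^*\}$. It also shows that the nonzero differences between levels are all distinct.

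\subsection{Proof}
There are countably many possible relations $\sum_Ia_IE_I=0$, and each $E_I$ is real analytic in $L$. It therefore suffices to show that no nontrivial relation holds for all $L$. Suppose that one does.

Consider the system
\begin{equation}\label{two}
x_j+2s\sum_l\arctan(x_j-x_l)=\varepsilon I_j .
\end{equation}
For $s=1/gL$ and $\varepsilon=2\pi s$ it is \eqref{bethe} with $x=\lambda/g$. Near the origin, $\mathsf E_I(s,\varepsilon)=\sum_jx_j^2$ is a power series with rational coefficients. Each homogeneous component of $\sum a_I\mathsf E_I$ is a rational polynomial that vanishes at $(1,2\pi)$. Since $\pi$ is transcendental, $\sum a_I\mathsf E_I(s,\varepsilon)=0$ identically in both variables.

Put $A_d=\arctan(d\varepsilon)$. The functions $A_1,A_2,\ldots$ are algebraically independent over $\mathbb C(\varepsilon)$, because continuation around $i/d$ shifts $A_d$ by $\pi$ and leaves the others unchanged. Expand $x_j=\varepsilon I_j+\sum_{m\geq1}s^mx_j^{(m)}$. The first coefficient is the linear form
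\[
y_j=x_j^{(1)}=-2\sum_pA_{I_j-I_p}.
\]
By induction from \eqref{two}, for $m\geq1$ the coefficient $x_j^{(m+1)}$ is a polynomial in the $A_d$ over $\mathbb Q(\varepsilon)$ of degree at most $m$. Its part of degree $m$ is
\[
-\frac2{m!}\sum_l\arctan^{(m)}\bigl(\varepsilon(I_j-I_l)\bigr)(y_j-y_l)^m .
\]
For $m\geq2$, the part of degree $m$ in the coefficient of $s^{m+1}$ of $\mathsf E_I$ comes from $2\sum_j(\varepsilon I_jx_j^{(m+1)}+y_jx_j^{(m)})$. It equals
\[
-\frac4{m!}\sum_{j>l}\phi^{(m)}\bigl(\varepsilon(I_j-I_l)\bigr)(y_j-y_l)^m,\qquad\phi(x)=x\arctan x .
\]
Since $\phi''(x)=2/(1+x^2)^2$, the rational functions $\phi^{(m)}(d\varepsilon)$, $d\geq1$, have distinct poles and are linearly independent. Hence
\[
\sum_Ia_I\sum_{j,l:\;I_j-I_l=d}(y_j-y_l)^m=0\qquad\text{for all }d\geq1,\ m\geq2 .
\]
By a Vandermonde argument, for each $d$ the total coefficient of every nonzero linear form in this sum is zero.

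To compare the forms, substitute $\sin(d\alpha)$ for $A_d$ throughout. If $I_j-I_l=d$ and $o=(I_j+I_l)/2$, then $y_j-y_l$ becomes
\[
-4\sin(d\alpha/2)\sum_p\cos\bigl((I_p-o)\alpha\bigr).
\]
So the form is nonzero, and together with $d$ it determines the multiset of distances $|I_p-o|$.

Choose $I$ of largest diameter among the sets with $a_I\neq0$, and take its two smallest elements as the pair. The distances are $d/2,d/2,r_3,\ldots,r_n$ with $d/2<r_3<\cdots<r_n$. Some other set $I'$ with $a_{I'}\neq0$ must have the same distances from a point $o'$. If its points at distances $r_3,\ldots,r_n$ all lie on one side of $o'$, then $I'$ is congruent to $I$. Otherwise its diameter is at least $r_n+r_3$, which exceeds the diameter $r_n+d/2$ of $I$. Both cases are impossible. \qed

\section{Relaxation}\label{sec7}
In this final section we follow an initial state in time. We first show that the rapidity distribution can be measured locally.

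\subsection{Local Conserved Charges}
The power sums of the rapidities can have infinite expectation in natural initial states \cite{KSCCI}. We use instead the bounded charges
\[
Q_s\psi_\lambda=\sum_je^{is\lambda_j}\,\psi_\lambda,\qquad s>0,
\]
of the kind proposed in \cite{EMP}. For a local observable write $\overline O=L^{-1}\int_0^L\tau_aO\,da$. Put $\|\varphi\|_H^2=\langle\varphi,(H+n)\varphi\rangle/L$, in the sense of quadratic forms.

Let $\ell=1+s<L$, and define $q_s$ on $\mathcal H_{K,\ell}$ by
\begin{equation}\label{qs}
(q_sF)(x)=\sum_{j:\;x_j<1}\Ext F(x+se_j).
\end{equation}
Let $q_{s,M}$ equal $q_s$ for $K\leq M$ and zero for $K>M$.

\begin{lemma}\label{charge:lem}
The operator $q_{s,M}$ is a local observable, and
\[
|\langle\varphi,(L^{-1}Q_s-\overline{q_{s,M}})\varphi'\rangle|\leq C_sM^{-1/2}\|\varphi\|_H\|\varphi'\|_H .
\]
\end{lemma}

\begin{proof}
Freeze $x_1,\ldots,x_{j-1}$. By Lemma \ref{loc:lem}, the $j$-th term of \eqref{qs} can be computed by extending in the last $K-j+1$ variables only. By \eqref{iso} its norm is at most $\sqrt K$. So $q_s$ has norm at most $K^{3/2}$ on $\mathcal H_{K,\ell}$.

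We have $Q_s\psi_\lambda(x)=\sum_j\psi_\lambda(x+se_j)$. By Lemma \ref{loc:lem} and \eqref{per}, the operator $\tau_aq_s$ produces the terms of those particles that lie in $[a,a+1)$. Hence $Q_s=\int_0^L\tau_aq_s\,da$. Since $K^{3/2}\leq M^{-1/2}K^2$ for $K>M$, it remains to show that
\begin{equation}\label{Nsq}
\int_0^L\mathcal N_a^2\,da\leq C_s(H+n),
\end{equation}
where $\mathcal N_a$ counts the particles in $[a,a+\ell]$.

Suppose that this interval holds $K\geq2$ particles. Divide it into $\lfloor K/2\rfloor$ equal cells, of length $b\leq3\ell/K$. At least $K$ ordered pairs $i\neq j$ share a cell. If $x_j$ lies in the cell $J$, then
\[
\int_J|\varphi|^2dx_i\leq2b\,|\varphi|^2\big|_{x_i=x_j}+2b^2\int_J|\partial_i\varphi|^2dx_i .
\]
Summing over pairs gives, on this part of configuration space,
\[
K^2\int|\varphi|^2\leq6\ell\sum_{i\neq j}\int\delta(x_i-x_j)|\varphi|^2+18\ell^2\sum_i\int|\partial_i\varphi|^2,
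\]
where the sums run over the particles in the interval. Summation over $K$ and integration over $a$ give \eqref{Nsq}.
\end{proof}

\begin{remark}
Taking $\varphi=\varphi'=\psi_\lambda$ shows that $\int e^{isk}\rho(dk)=\lim_M\omega^\rho(q_{s,M})$. So $\omega^\rho$ determines $\rho$. Two sequences of eigenstates as in Theorem \ref{eth:thm} thus have the same local limit if and only if they have the same limiting rapidity distribution.
\end{remark}

\subsection{Ergodic Initial States}
A translation invariant state $\omega^0$ on the line is \emph{ergodic} if
\[
\omega^0\bigl(|O_R-\omega^0(O)|^2\bigr)\to0\quad(R\to\infty),\qquad O_R=R^{-1}\int_0^R\tau_aO\,da,
\]
for every local observable $O$. This holds whenever correlations decay at large distance.

\begin{theorem}[Relaxation]\label{rel:thm}
For a sequence $L\to\infty$ let $W$ be translation invariant density matrices on $\mathcal H_{n,L}$, $n\geq2$. Assume that $\Tr W(H+n)\leq AL$ and that $W$ converges locally to an ergodic state $\omega^0$. Put $p_\lambda=\langle\psi_\lambda,W\psi_\lambda\rangle$ and $W(t)=e^{-itH}We^{itH}$.
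\begin{itemize}
\item[(i)] Under $(p_\lambda)$, the measure $\nu_\lambda$ converges in probability to the measure $\rho$ with
\[
\int e^{isk}\rho(dk)=\lim_{M\to\infty}\omega^0(q_{s,M}),\qquad s>0 .
\]
The diagonal ensemble $\sum p_\lambda\omega^\lambda$ converges locally to $\omega^\rho$.
\item[(ii)] Assume in addition that $L\notin\mathcal X_g$ and
\begin{equation}\label{mirror}
\sum_{\lambda\neq\lambda^*}\sqrt{p_\lambda p_{\lambda^*}}\longrightarrow0,
\end{equation}
where $p_{\lambda^*}=0$ if $\lambda^*$ is not a Bethe vector. Then for every $\ell$
\[
\lim_{L\to\infty}\lim_{T\to\infty}\Bigl\|\frac1T\int_0^TW(t)_\ell\,dt-\omega^\rho_\ell\Bigr\|_1=0 .
\]
\item[(iii)] If moreover $W$ has a definite momentum and $\max_\lambda p_\lambda\to0$, then for every $\ell$
\begin{equation}\label{most}
\lim_{L\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T\|W(t)_\ell-\omega^\rho_\ell\|_1\,dt=0 .
\end{equation}
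\end{itemize}
\end{theorem}

Condition \eqref{mirror} holds if the momentum lies outside $(\pi n/L)\mathbb Z$ with probability tending to one. By part (i), it also holds if $\rho$ is not symmetric about its mean.

\begin{proof}
(i) The average $\overline O$ is also the average of $O_R$ over the circle. By translation invariance, $\Tr W|\overline O-m|^2\leq\Tr W|O_R-m|^2$ for any constant $m$. Let $L\to\infty$ and then $R\to\infty$. Ergodicity gives
\begin{equation}\label{lln}
\Tr W|\overline O-\omega^0(O)|^2\longrightarrow0 .
\end{equation}
Let $m=\omega^0(q_{s,M})$. There is a unitary $U$, diagonal in the Bethe basis, with $|L^{-1}Q_s-m|=U(L^{-1}Q_s-m)$. It preserves $\|\cdot\|_H$. So Lemma \ref{charge:lem} and \eqref{lln} give
\[
\limsup_{L\to\infty}\sum_\lambda p_\lambda\Bigl|\int e^{isk}\nu_\lambda(dk)-\omega^0(q_{s,M})\Bigr|\leq C_sM^{-1/2}.
\]
Thus $\omega^0(q_{s,M})$ has a limit as $M\to\infty$, and the Fourier transform of $\nu_\lambda$ converges to it in probability. The energy bound makes the laws of $\nu_\lambda$ tight, so $\nu_\lambda\to\rho$ in probability. Corollary \ref{ens:cor} now applies.

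(ii) The time average of $W(t)$ converges in trace norm to $\sum_EP_EWP_E$, where the $P_E$ are the spectral projections of $H$. Since $W$ commutes with the momentum, Theorem \ref{res:thm} shows that the only off-diagonal entries that survive are those between $\lambda$ and $\lambda^*$. Their trace norm is bounded by the sum in \eqref{mirror}.

(iii) In a fixed momentum sector the levels have multiplicity at most two, and their nonzero differences are distinct. As in \cite{Re}, the variance in time of $\Tr W(t)O$ is therefore
\[
\sum_{E\neq E'}|\Tr P_EWP_{E'}O|^2\leq4\sum_{\lambda,\mu}p_\lambda p_\mu|\langle\psi_\mu,O\psi_\lambda\rangle|^2\leq4\|O\|^2\max_\lambda p_\lambda .
\]
Together with (ii), this proves \eqref{most} after compression by any finite rank projection $P$ that is a local observable on $[0,\ell]$. Choose $P$ with $\omega^\rho(1-P)$ small. Every density matrix $\varrho$ satisfies $\|\varrho-P\varrho P\|_1\leq2(\Tr\varrho(1-P))^{1/2}$. By (ii), the compression therefore causes a small error on time average.
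\end{proof}

\subsection{The Ideal Condensate}
Let $\Omega\in\mathcal H_{n,L}$ be the normalized constant function, which is the ground state for $g=0$. In the next statement $I_\alpha$ denotes the modified Bessel function.

\begin{theorem}[Relaxation of the Condensate]\label{bec:thm}
Let $g>0$ and $D>0$, and let $L\to\infty$ outside $\mathcal X_g$ with $n/L\to D$. Then the states $e^{-itH}\Omega$ satisfy \eqref{most}, where $\rho$ is determined by
\begin{equation}\label{bessel}
\int\frac{\rho(dk)}{\eta-ik}=\sqrt{\frac Dg}\;
\frac{I_{2\eta/g}(4\sqrt{D/g})}{I_{2\eta/g-1}(4\sqrt{D/g})},\qquad\eta>2D .
\end{equation}
\end{theorem}

Equation \eqref{bessel} is the Stieltjes transform of the distribution found in \cite{DWBC} by the quench action method.

\begin{proof}
The state $\Omega$ has momentum zero and energy $gn(n-1)/L$. It converges locally to the state $\omega^0$ whose $K$-particle block on $[0,\ell]$ has the constant kernel $e^{-D\ell}D^K$. This state factorizes over disjoint intervals, so it is ergodic. By the selection rule proved in \cite{BDWC}, $\langle\Omega,\psi_\lambda\rangle=0$ unless the set of rapidities is invariant under $k\mapsto-k$. Hence the sum in \eqref{mirror} is zero. It remains to show that $\max p_\lambda\to0$ and to compute $\rho$.

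Write $\Gamma=\Ext1$ for the extension of the constant function, in any number of variables. It is bounded and translation invariant. In two variables it equals $1$ for $x_1<x_2$ and $2e^{-g(x_1-x_2)/2}-1$ for $x_1>x_2$.

\emph{Step 1: no eigenstate keeps a finite weight.} Suppose that $p_\lambda\geq\delta>0$ along a subsequence. These Bethe vectors are $A$-bounded for some $A$. For a local observable $O\geq0$ we have $\omega^\lambda(O)\langle\Omega,\overline O\Omega\rangle\geq|\langle\psi_\lambda,\overline O\Omega\rangle|^2$. So \eqref{lln} gives $\liminf\omega^\lambda(O)\geq\delta\,\omega^0(O)$.

Fix a real nonzero $\varphi\in C_c^\infty(0,1)$. For integers $b$ put $\varphi_b(x)=e^{ibx}\varphi(x)$ and $\Phi_b=\varphi_b\otimes\varphi_{-b}$. Take for $O$ the rank one operator on $\mathcal H_{2,1}$ with quadratic form $|\langle\Phi_b,\Ext F\rangle|^2$. By Lemma \ref{loc:lem}, $\omega^\lambda(O)\leq\|\langle\Phi_b,V_2\rangle\|^2$ and $\omega^0(O)=e^{-D}D^2|\langle\Phi_b,\Gamma\rangle|^2$. The derivative of $\Gamma$ with respect to $x_1-x_2$ jumps by $-g$ on the diagonal, so $b^2\langle\Phi_b,\Gamma\rangle\to g\|\varphi\|_2^2$ as $b\to\infty$. Thus $\liminf_Lb^2\|\langle\Phi_b,V_2\rangle\|$ is bounded below by a positive constant for all large $b$.

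On the other hand, \eqref{repro}, \eqref{multi} and the rapid decay of $\hat\varphi$ give
\[
\sum_bb^2\|\langle\Phi_b,V_2\rangle\|\leq C\sum_bb^2\|\chi*\varphi_b\|_*\|\chi*\varphi_{-b}\|_*\leq C_\varphi\|\chi\|_{H^1}^2 .
\]
The right side is bounded uniformly in $L$, which is a contradiction.

\emph{Step 2: an integral identity.} Put $\mathsf e_k(y)=\exp(-\sum_{j=1}^k(\eta+g(k-j))y_j)$. We claim that every bounded continuous $g$-symmetric function $\Phi$ on $\R^{k+1}$ satisfies
\begin{equation}\label{string}
\int_{\Ch_k^+}\mathsf e_k(y)\bigl(\Phi(0,y)-\Phi(y,0)\bigr)\,dy=gk(k+1)\int_{\Ch_{k+1}^+}\mathsf e_{k+1}\Phi .
\end{equation}
Expanding $\prod_{l=1}^m(1\pm g/(a-a_l))$ in partial fractions and at $a=\infty$ gives
\begin{equation}\label{pf}
\sum_{j=1}^ma_j\prod_{l\neq j}\Bigl(1\pm\frac g{a_j-a_l}\Bigr)=\sum_ja_j\pm g\binom m2 .
\end{equation}
Let $a_j=\eta-i\xi_j$, so that $f(\xi_j,\xi_l)=1+g/(a_j-a_l)$. Integrating over the common translation of the variables and using \eqref{pf} shows by induction that $\int_{\Ch_m^+}\mathsf e_m\Psi(\xi;\cdot)=\prod_ja_j^{-1}$. The difference of the two identities \eqref{pf} for $m=k+1$ then gives \eqref{string} for $\Phi=\Psi(\xi;\cdot)$.

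Next let $F$ be continuous with compact support on the closure of $\Ch_{k+1}$. By Proposition \ref{ext:prp}(iii), $e^{t\Delta}\Ext F$ is a superposition of the $\Psi(\xi;\cdot)$. On $\Ch_{k+1}$ it solves the heat equation with the Robin conditions of the gas on the line. By the Feynman-Kac formula it tends to $F$ uniformly there as $t\to0$. Since $\Ext$ is bounded on $L^\infty$, it tends to $\Ext F$ uniformly on $\R^{k+1}$. So $\Ext F$ is continuous and satisfies \eqref{string}. A cutoff and Lemma \ref{loc:lem} extend this to bounded continuous $F$. This proves the claim, and it shows that $\Gamma$ is continuous.

\emph{Step 3: the distribution $\rho$.} By Lemma \ref{loc:lem}, the first argument of $\Gamma$ may be deleted if it is the smallest, and the last may be deleted if it is the largest. Let $z$ be the ordered points of a Poisson process of intensity $D$ on $(0,R)$, and let $z^x$ be those to the right of $x$. From \eqref{qs} we get
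\begin{equation}\label{poisson}
\int e^{isk}\rho(dk)=\omega^0(q_s)=D\,\mathbb E\,\Gamma(s,z)\qquad(R\geq s).
\end{equation}
For $\ell\leq R$, Lemma \ref{loc:lem} and \eqref{iso} give
\[
\mathbb E\int_{\Ch_k[0,\ell]}|\Gamma(y,z)|^2dy\leq\sum_me^{-D\ell}D^m\binom{k+m}m\frac{\ell^{k+m}}{(k+m)!}=\frac{\ell^k}{k!}.
\]
For $\ell>R$ the same bound holds with an extra factor $e^{D(\ell-R)}$. Define $\phi_0=1$ and
\[
\phi_k(x)=\int_{\Ch_k^+}\mathsf e_k(y)\,\Gamma(x+y_1,\ldots,x+y_k,z^x)\,dy .
\]
Let $\eta>2D$. Since $\mathsf e_k(y)\leq e^{-\eta y_k}$, the above bounds show that $\mathbb E\phi_k(x)$ converges as $R\to\infty$, uniformly for $x\in[0,1]$. The limit is a constant $r_k/k!$, and $|r_k|\leq k!\,\eta^{-k}$.

Between the Poisson points we have $\phi_k'=k(\eta+g(k-1)/2)\phi_k-\phi_{k-1}$. At a Poisson point $x$, identity \eqref{string} gives $\phi_k(x+)-\phi_k(x-)=gk(k+1)\phi_{k+1}(x+)$. Integrate over $[0,1]$, take expectations, and let $R\to\infty$. The result is
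\[
\bigl(\eta+g(k-1)/2\bigr)r_k=r_{k-1}-gD\,r_{k+1}\quad(k\geq1),\qquad r_0=1 .
\]
With $\alpha=2\eta/g-1$ and $\zeta=4\sqrt{D/g}$, the solutions of this recurrence are spanned by $(gD)^{-k/2}I_{\alpha+k}(\zeta)$ and $(-1)^k(gD)^{-k/2}K_{\alpha+k}(\zeta)$, where $K_\alpha$ is the second modified Bessel function. Up to a power of $k$, the second solution grows like $k!\,(2D)^{-k}$. It is excluded because $\eta>2D$. Hence $r_1=(gD)^{-1/2}I_{\alpha+1}(\zeta)/I_\alpha(\zeta)$. By \eqref{poisson} the left side of \eqref{bessel} equals $Dr_1$, which completes the proof.
\end{proof}

\end{document}
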